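# On the convergence of formal CR maps at complex tangents and singular points

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Are two formally equivalent real-analytic submanifolds of $\mathbb C^N$ biholomorphic? At minimal CR points the answer is positive, by work of Baouendi–Ebenfelt–Rothschild [3], Merker [20] and Baouendi–Mir–Rothschild [4]. At a complex tangent it can be negative, as the hyperbolic surfaces of Moser and Webster [23] show. We prove here that neither a complex tangent nor a singular point is in itself an obstruction to convergence. To every irreducible real-analytic germ we attach an *order of nonminimality* $\mu$, and we show that formal maps belong to convergent families whenever $\mu\le1$. It follows that, for a general compact submanifold of real dimension greater than $N$, formal equivalence implies biholomorphic equivalence at *every* point, complex tangents included. The bound on $\mu$ is sharp. For $\mu=2$ we construct two submanifolds, minimal away from one elliptic complex tangent, which are formally but not holomorphically equivalent.

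## §2. Order of nonminimality and formal equivalences of real-analytic germs

### 2.1. Order of nonminimality

Let $X$ be an irreducible germ at $0$ of a real-analytic subset of $\mathbb C^N$, of dimension $n\ge1$. Let $\mathcal X$ be its complexification, in the variables $x=(Z,\zeta)$. Denote by $R$ the local ring of $\mathcal X$, by $\widehat R$ its completion and by $\widetilde R$ its normalization. In the module $\mathcal T$ of derivations of $\widetilde R$, the two families of CR vector fields are
$$\mathcal L=\{L\in\mathcal T: L\zeta=0\},\qquad \underline{\mathcal L}=\{L\in\mathcal T: LZ=0\}.$$
Let $\mathcal G$ be the submodule generated by these fields and their iterated brackets. Put
$$\mu(X)=\sup\{\operatorname{length}(\mathcal T/\mathcal G)_{\mathfrak p}:\ \mathfrak p\subset\widetilde R\text{ prime of height one}\}.\tag{2.2}$$
When $X$ is a submanifold, $\mu$ is the largest multiplicity of a common irreducible factor of all the $n\times n$ determinants formed from elements of $\mathcal G$. It is infinite if they all vanish.

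We call $X$ *generic* if $Z:\mathcal X\to\mathbb C^N$ has generic rank $N$. A generic $X$ is *holomorphically nondegenerate* if the gradients $\rho_Z$ of the functions $\rho$ vanishing on $\mathcal X$, together with their iterated derivatives along $\underline{\mathcal L}$, span $\mathbb C^N$ at a general point. We shall also use the condition

**(S)** the Segre variety $\{\zeta:(0,\zeta)\in\mathcal X\}$ has dimension $n-N$.

Let $X'\subset\mathbb C^{N'}$ be any real-analytic germ at $0$. A *formal map* $h:X\to X'$ is a series $h\in\mathbb C[[Z]]^{N'}$, $h(0)=0$, such that $\rho'(h(Z),\bar h(\zeta))=0$ in $\widehat R$ for every real-analytic $\rho'$ vanishing on $X'$. It is a *formal equivalence* if it has an inverse which is a formal map $X'\to X$.

**Theorem 2.3.** *Suppose that $\mu(X)\le1$, and let $h:X\to X'$ be a formal map. There exist a real-analytic germ $\mathcal H:(X\times\mathbb C^p,0)\to(X',0)$, holomorphic in the second variable, and $\hat\sigma\in\widehat R^p$ vanishing at $0$, such that $h=\mathcal H(x,\hat\sigma)$ in $\widehat R^{N'}$.*

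*If (S) holds, one can choose $\mathcal H\in\mathbb C\{Z,\sigma\}^{N'}$ and $\hat\sigma\in\mathbb C[[Z]]^p$, with $h(Z)=\mathcal H(Z,\hat\sigma(Z))$.*

*Remarks.* **(a)** The germ $X$ need not be smooth or CR, and nothing is assumed about $X'$ or the rank of $h$.

**(b)** A minimal CR point has $\mu=0$. An $m$-nonminimal hypersurface has $\mu=m$. Bishop surfaces, and all nowhere minimal manifolds, have $\mu=\infty$.

**(c)** Condition (S) is automatic at a CR point of a generic submanifold.

*Applications.*

• The first application concerns convergence.

**Corollary 2.4.** *Let $X$ be generic, with $\mu(X)\le1$. A formal map $h:X\to X'$ converges in each of the following cases:*

1. *$X'$ contains no complex curve in some neighbourhood of $0$;*
2. *$h$ is a formal equivalence and $X$ is holomorphically nondegenerate.*

• The second concerns a question of Merker [19, Problem 15.1], who asked for an analogue of Artin's theorem [2] for formal maps between real-analytic sets. Say that $X$ satisfies the *formal principle* if every real-analytic germ formally equivalent to $X$ is biholomorphic to $X$.

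**Corollary 2.5.** *Suppose that $\mu(X)\le1$ and that (S) holds. Every formal map $X\to X'$ agrees to any prescribed order with a holomorphic map sending $X$ into $X'$. Moreover $X$ satisfies the formal principle.*

• The third concerns complex tangents. In dimension $n>N$, the hypotheses above fail only in infinite codimension.

**Corollary 2.6.** *Let $N<n<2N$. For every $k$ there is a real algebraic set of codimension at least $k$, in some space of jets of maps $(\mathbb R^n,0)\to(\mathbb C^N,0)$, such that every real-analytic immersion with jet outside this set defines a germ satisfying $\mu=0$ and (S).*

*Consequently, the real-analytic immersions of a compact $n$-manifold into $\mathbb C^N$ which satisfy the formal principle at every point contain a subset that is open and dense for the $C^\infty$ topology.*

In codimension two, the quadratic terms give an explicit criterion. Write $M$ as $w=F(z,\bar z)$, with $z\in\mathbb C^m$ and $F=O(2)$. The complex tangent is *nondegenerate* if $z\mapsto F_{\bar z}$ is a real local diffeomorphism at $0$. It is *flat* if $F_{z\bar z}(0)$ is a complex multiple of a Hermitian matrix.

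**Corollary 2.7.** *For $m\ge3$, a real-analytic submanifold of codimension two in $\mathbb C^{m+1}$ has $\mu=0$ and satisfies the formal principle at every nondegenerate complex tangent which is not flat.*

Neither hypothesis of Corollary 2.5 can be removed.

**Theorem 2.8.** **(a)** *There are two real-analytic submanifolds of $\mathbb C^2_z\times\mathbb C^3_y\times\mathbb C_w$, both of the form*
$$w=|z|^2+|y|^2+\tfrac12\operatorname{Re}(y\cdot y)+O(3),$$
*which are formally but not biholomorphically equivalent at $0$. They satisfy (S) and have $\mu=2$. They lie in strictly pseudoconvex hypersurfaces, and are CR and minimal at every point other than $0$.*

**(b)** *There are real-analytic submanifolds $M\subset\mathbb C^3$ and $M'\subset\mathbb C^5$, with $\mu(M)=0$, and a formal map $M\to M'$ whose $1$-jet is not that of any holomorphic map sending $M$ into $M'$.*

### 2.9. Comparison with earlier results

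At minimal CR points, the statements about equivalences are those of [20] and [4]. At such points, approximation for real-algebraic targets is due to Meylan–Mir–Zaitsev [21], and Corollary 2.4(1) to Lamel–Mir [16]. Juhlin–Lamel [14] treated equivalences of $1$-nonminimal hypersurfaces, and Kossovskiy–Shafikov [15] found divergent equivalences of $m$-nonminimal ones for $m\ge2$. In all these works the source is a CR manifold.

At complex tangents, the convergence theorems known to us concern either dimension $n\le N$, as in [23, 12], or nowhere minimal manifolds, as in [13]. See the survey [11], and [6] for the role of small divisors. These cases have $\mu=\infty$ and are disjoint from ours.

*Remark on the method.* We do not propagate convergence along Segre chains, which may remain in the singular locus. We linearize the reflection identities, and show that the two conjugate families of CR fields force the resulting connection to be regular singular.

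Several ideas are borrowed. Conjugation is used as in [22] and [20]. Reflection ideals come from [4], the Zariski closure of the graph from [21], and the link between divergence and deformations from [16]. The use of Gabber's theorem in §5 follows Fernando [8]. Section 6 adapts André's proof [1] of Deligne's regularity criterion [7]. The examples of §10 rest on the Stokes phenomenon, brought into CR geometry in [15], and on the classical Osgood–Gabrielov construction.

## §3. Notation and preliminaries

### 3.1. Rings and derivations

Prime ideals of analytic local algebras remain prime under completion, and normality is preserved. In particular $\widehat R$ has a fraction field $K$. Choose linear forms $\xi_1,\dots,\xi_n$ defining a finite map $\mathcal X\to\mathbb C^n$. Then $K$ is finite over $K_0=\operatorname{Frac}\mathbb C[[\xi]]$.

The derivations $\partial/\partial\xi_i$ extend to $K$ and form a basis of $\operatorname{Frac}(R)\otimes\mathcal T$. Any element of this space preserves $R$ after multiplication by a suitable nonzero element of $R$. We write $\mathsf E=\sum\xi_i\,\partial/\partial\xi_i$, and $\operatorname{ord}$ for the order at the origin on $K_0$.

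### 3.2. Three known theorems

**(P)** (Płoski [24].) If $\Psi(x,y)$ is convergent and $\Psi(x,\hat y(x))=0$ with $\hat y$ formal, $\hat y(0)=0$, then $\hat y=\mathcal H(x,\hat\sigma(x))$, where $\mathcal H$ is convergent, $\hat\sigma$ is formal, both vanish at $0$, and $\Psi(x,\mathcal H(x,\sigma))\equiv0$.

**(G)** (Gabrielov [10]; see [5].) Let $\varphi:(\mathbb C^a,0)\to(\mathbb C^b_y,0)$ be holomorphic of generic rank $r$, and let $\mathfrak Q$ be the kernel of $\varphi^*$ on $\mathbb C[[y]]$. If $\dim\mathbb C[[y]]/\mathfrak Q\le r$, then $\mathfrak Q$ is generated by convergent series. If $r=b$, a formal series with convergent pull-back is convergent.

**(M)** (Malgrange [18].) Let $y\in t\mathbb C[[t]]$ satisfy $\Psi(t,y,t\partial_ty,\dots,(t\partial_t)^sy)=0$, with $\Psi(t,Y_0,\dots,Y_s)$ convergent. Suppose that, along $y$, the series $\Psi_{Y_s}$ is nonzero and divides every $\Psi_{Y_i}$. Then $y$ converges.

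We also use Fuchs' criterion. For a derivation preserving a discrete valuation ring $O$ and its maximal ideal, a vector of a differential module lies in a finitely generated stable $O$-module if and only if it has a minimal monic equation with coefficients in $O$.

### 3.3. Implicit functions

Let $B$ be $\widehat R$ or $\mathbb C[[t]]$, and let $f$ be a vector with entries in its maximal ideal. Let $\mathcal A\subset B[[u]]$ be a $\mathbb C$-subalgebra containing the $u_i$ and stable under the $\partial/\partial u_i$. Put $I=\{G\in\mathcal A:G(f)=0\}$.

Let $r$ be the rank of the family of gradients $G_u(f)$, $G\in I$. Choose $F\in I^r$ and a splitting $u=(u',u'')$ such that $\Delta=\det F_{u''}$ satisfies $\Delta(f)\ne0$. Expanding in powers of $u-f$, we obtain a unique $Y\in\operatorname{Frac}(B)[[\eta]]^r$ with $Y(0)=f''$ and $F(f'+\eta,Y(\eta))=0$. Put
$$\mathfrak Q=\{G\in B[[u]]:G(f'+\eta,Y(\eta))=0\}.$$

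**Lemma 3.4.** *The ideal $\mathfrak Q$ is prime of height at least $r$, and $I\subset\mathfrak Q\subset(u-f)$.*

*Proof.* Clearly $\mathfrak Q$ is prime and lies in $(u-f)$. It contains the $F_i$, which are part of a regular system of parameters of the localization at $(u-f)$. This gives the height.

Consider the fields
$$V_j=\Delta\,\partial_{u'_j}-\big(\operatorname{adj}(F_{u''})F_{u'_j}\big)\cdot\partial_{u''}.$$
They preserve $\mathcal A$ and annihilate $F$. By the definition of $r$, we have $(V_jG)(f)=0$ for $G\in I$, so they preserve $I$. On the graph of $Y$ they become $\Delta\,\partial_{\eta_j}$. The image of $I$ therefore generates a proper ideal of $\operatorname{Frac}(B)[[\eta]]$ stable under all the $\partial_{\eta_j}$. Such an ideal is zero. ∎

In the next lemma, $\Lambda$ is $\mathbb C$ or the ring of holomorphic functions on a ball.

**Lemma 3.5.** *Let $F\in\Lambda[[t,u]]^r$, and let $f$ have entries in $t\Lambda[[t]]$. Suppose that $F(f)=0$ and that $\Delta(f)$ is $t^\nu$ times a unit. Let $P$ be the truncation of $f$ at degree $2\nu$. There is $\Theta(t,\eta)$, with entries in $\Lambda[[t,\eta]]$ and no constant term, such that*
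$$F(\Theta)=0,\qquad\Theta'=P'+t^{2\nu}\eta,\qquad\Theta\big(t,t^{-2\nu}(f'-P')\big)=f,$$
*and $\Delta(\Theta)$ is $t^\nu$ times a unit. A series vanishes on $\Theta$ if and only if it vanishes on the graph of the implicit function $Y$ at $f$. If $\Lambda=\mathbb C$ and $F$ converges, then $\Theta$ converges.*

*Proof.* Substitute $u=(P'+t^{2\nu}\eta,\ P''+t^\nu\psi)$ in $F=0$ and multiply by $t^{-\nu}F_{u''}(P)^{-1}$. The matrix $t^\nu F_{u''}(P)^{-1}$ has no pole, and $F(P)=O(t^{2\nu+1})$. The equation thus becomes
$$\psi+O(t)+O(\eta)+O(|\psi|^2)=0.$$
The implicit function theorem gives $\psi(t,\eta)$, hence $\Theta$. By uniqueness, $\Theta$ passes through $f$, and its expansion there is $(f'+t^{2\nu}\eta,\,Y(t^{2\nu}\eta))$. ∎

### 3.6. Analytic differentials

Let $\Omega_R$ be the $\widehat R$-module generated by symbols $df$, $f\in\widehat R$, subject to the relations
$$d[G(x,f_1,\dots,f_k)]=\sum G_{y_i}(x,f)\,df_i\qquad(G\in R\{y\},\ f_i(0)=0).\tag{3.7}$$
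Thus $d$ is a derivation which annihilates convergent series. Put $\Omega=K\otimes\Omega_R$ and extend $d$ to $K$. For a derivation $D$ of $R$, set
$$\nabla_D(a\,df)=D(a)\,df+a\,d(Df).\tag{3.8}$$
The chain rule shows that this respects (3.7). It is $R$-linear in $D$, so it extends $K$-linearly to $K\otimes\mathcal T$. Formula (3.8) remains valid for $D\in\operatorname{Frac}(R)\otimes\mathcal T$. In particular the $\nabla_{\partial/\partial\xi_i}$ commute, and $\nabla$ is flat.

The module $\Omega_R$ is functorial in $R$. We write $\Omega_1=\mathbb C((t))\otimes\Omega_{\mathbb C\{t\}}$. An element of $\Omega_1$ is *Fuchsian* if it lies in a finitely generated $\mathbb C[[t]]$-module stable under $\nabla_{t\partial_t}$. Fuchsian elements form a $\mathbb C((t))$-subspace.

Finally, let $K^+$ and $K^-$ be the subfields of $K$ annihilated by $\underline{\mathcal L}$ and by $\mathcal L$. They contain the formal series in $Z$ and in $\zeta$, respectively. Put $\Omega^\pm=K\,dK^\pm$.

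## §4. Convergence of the reflection ideal along arcs

Throughout §§4–8 we assume $\mu(X)\le1$.

### 4.1. The reflection ideal

Apply 3.3 with $B=\widehat R$ and $f=h$. Take for $\mathcal A$ the algebra of all series $G(x,u,g(\zeta))$, where $G\in R\{u,v\}$ and $g$ is any finite family of formal series in $\zeta$ vanishing at $0$. Then $I$ contains the series $\rho'(u,\bar h(\zeta))$. We call $\mathfrak Q$ the *reflection ideal*. Let
$$\mathfrak q=\{\Psi\in R\{u\}:\Psi(x,h)=0\}\subset I.$$

**Proposition 4.2.** *One has $\mathfrak Q=\mathfrak q\,\widehat R[[u]]$.*

Write $F=F(x,u,g)$ with $g=(g_1,\dots,g_q)$, and put
$$A=-\operatorname{adj}(F_{u''})F_v,\qquad\mathcal E=\{a\in K^q:a\cdot dg\in\Omega^+\}.$$

**Lemma 4.3.** *All Taylor coefficients of the rows of $A(h'+\eta,Y(\eta))$ belong to $\mathcal E$.*

*Proof.* Let $L\in\underline{\mathcal L}$ preserve $R$. Acting on coefficients, it preserves $\mathcal A$. Since $Lh=0$, it preserves $I$, so $LF\in\mathfrak Q$ by Lemma 3.4. Applying $L$ to $F(h'+\eta,Y)=0$ gives $F_{u''}\,LY=0$. Hence the coefficients of $Y$ lie in $K^+$.

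Now apply $d$ to the same identity, coefficient by coefficient. This gives
$$\Delta^{-1}A\,dg=dY-Y_\eta\,dh'.\tag{4.4}$$
The coefficients of the right side lie in $\Omega^+$. ∎

The proposition will follow from two statements, proved in §§5–6 and §7.

**Step 1.** *Every $\omega\in\Omega^+\cap\Omega^-$ satisfies an equation*
$$\nabla_{\mathsf E}^s\omega+a_1\nabla_{\mathsf E}^{s-1}\omega+\dots+a_s\omega=0,\qquad a_j\in K_0,\quad\operatorname{ord}a_j\ge0.\tag{4.5}$$

**Step 2.** *If $y\in\mathbb C[[t]]$ and $dy\in\Omega_1$ is Fuchsian, then $y$ converges.*

*Proof of Proposition 4.2.* We first construct a family of arcs in $\mathcal X$. Choose a small ball $\mathbb B\subset\mathbb C^n$ whose closure avoids the tangent cone of the branch locus of $\xi$. The pull-back of the covering $\xi$ by $(t,c)\mapsto tc$ is unramified for $c\in\mathbb B$ and small $t\ne0$. For some $e\ge1$, we therefore get a holomorphic map $\gamma(t,c)\in\mathcal X$ with
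$$\xi(\gamma(t,c))=t^ec,\qquad\gamma(0,c)=0.$$
Let $\Lambda=\mathcal O(\mathbb B)$. The map $\gamma^*:\widehat R\to\Lambda[[t]]$ is injective, because every nonzero element of $\widehat R$ divides a nonzero element of $\mathbb C[[\xi]]$. The identity $t\partial_t\circ\gamma^*=e\,\gamma^*\circ\mathsf E$ holds on $K_0$, hence on its finite extension $K$.

Let $a^{(i)}$ be the reduced echelon basis of $\mathcal E$, with pivots $j_i$. Put $\omega_i=a^{(i)}\cdot dg\in\Omega^+\cap\Omega^-$. Choose $\delta\in\widehat R\setminus\{0\}$ such that the $a^{(i)}$, the operator $\nabla_{\mathsf E}$ and the equations (4.5) of the $\omega_i$ are defined over $\widehat R[1/\delta]$, and these equations hold in $\Omega_R[1/\delta]$.

Replace $\mathbb B$ by a smaller ball on which $\delta$ and $\Delta(h)$ pull back to units times powers of $t$. The pull-backs of the $a_j$ then lie in $\Lambda[[t]]$. So for each arc $\gamma_c=\gamma(\cdot,c)$, the elements $\gamma_c^*\omega_i$ are Fuchsian.

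Apply Lemma 3.5 to $\gamma^*F$ and $\gamma^*h$, and put $\eta=tb$. We obtain a homomorphism
$$\chi:\widehat R[[u]]\to\Lambda[b][[t]],\qquad G\mapsto(\gamma^*G)(\Theta(t,tb)),$$
whose kernel is exactly $\mathfrak Q$.

Fix $(c,b)$, and let $y(t)=\Theta''(t,tb)$. In the identity
$$F\big(\gamma_c(t),\,P'(t)+t^{2\nu+1}b,\,y(t),\,\gamma_c^*g\big)=0,$$
the first two arguments converge. Hence $dy=\chi(\Delta)^{-1}\chi(A)\,d\gamma_c^*g$ in $\Omega_1$.

Let $\alpha$ be a row of $A$. By Lemma 4.3, the entries of $\alpha-\sum\alpha_{j_i}a^{(i)}$ belong to $\mathfrak Q$ after multiplication by a power of $\delta$. Each component of $dy$ is therefore a linear combination of the $\gamma_c^*\omega_i$. By Step 2, $y$ converges.

The coefficients $y_k(c,b)$ of $y$ are holomorphic, and the closed sets $\{(c,b):|y_k|\le C^{k}\text{ for all }k\}$, $C\in\mathbb N$, cover $\mathbb B\times\mathbb C^{N'-r}$. By Baire's theorem one of them has an interior point $(c_0,b_0)$. Thus $(t,c,b)\mapsto(\gamma,\Theta)$ is holomorphic near $(0,c_0,b_0)$, and it sends that point to the origin.

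Its generic rank is at least $n+N'-r$, as the components $\xi$ and $u'$ show. By the identity principle, its ideal of formal relations is the preimage of $\mathfrak Q$ in $\mathbb C[[x,u]]$. By Lemma 3.4, the quotient by this ideal has dimension at most $n+N'-r$. Now (G) shows that $\mathfrak Q$ has convergent generators. They vanish at $u=h$, so they lie in $\mathfrak q$. ∎

## §5. The two conjugate families of CR derivations

**Lemma 5.1.** *The space $\Omega^+$ is stable under $\nabla$. Every finite-dimensional stable subspace $U\subset\Omega^+$ has a basis in which $\nabla_D$ has matrix $\sum_jD(Z_j)\Gamma_j$, where the $\Gamma_j$ have entries in $K^+$. The same holds for $\Omega^-$, with $\zeta$ and $K^-$.*

*Proof.* Choose among the $Z_j$ a maximal family with independent differentials on $\mathcal X$, and complete it to $n$ such functions by adding $\lambda_k\in R$. The dual derivations commute, and the $\partial_{\lambda_k}$ span $\operatorname{Frac}(R)\otimes\underline{\mathcal L}$. Hence the $\partial_{Z_j}$ preserve $K^+$, and (3.8) shows that $\Omega^+$ is stable.

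The space $\Omega^+$ has a basis of vectors $df$, $f\in K^+$, which are killed by the $\nabla_{\partial_{\lambda_k}}$. Take the reduced echelon basis of $U$ relative to it. The $\lambda_k$-derivatives of these vectors lie in $U$ and have zero pivot entries, so they vanish. By flatness, the matrices $\Gamma_j$ of the $\nabla_{\partial_{Z_j}}$ are killed by the $\partial_{\lambda_k}$. ∎

**Lemma 5.2.** *Every $\omega\in\Omega^+\cap\Omega^-$ lies in a finite-dimensional stable subspace $U\subset\Omega^+\cap\Omega^-$.*

*Proof.* Let $\mathcal D=K\langle\partial_{\xi_1},\dots,\partial_{\xi_n}\rangle$, filtered by order, and let $U=\mathcal D\omega$. The radical $J$ of the annihilator of $\operatorname{gr}U$ does not depend on the good filtration of $U$. Gabber's theorem [9] states that $J$ is closed under Poisson brackets; it applies because $\operatorname{gr}\mathcal D$ is a commutative noetherian $\mathbb Q$-algebra.

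Since $\omega\in\Omega^+$, it lies in a finite-dimensional subspace $U_0\subset U$ stable under $\underline{\mathcal L}$. For $L\in\underline{\mathcal L}$ we have $[L,\mathcal D_k]\subset\mathcal D_k$, so $L$ preserves each term of the good filtration $\mathcal D_kU_0$. Its symbol therefore lies in $J$. The same holds for $L\in\mathcal L$, since $\omega\in\Omega^-$.

Thus $J$ contains the symbols of all elements of $\mathcal G$. These span $K\otimes\mathcal T$, because $\mu$ is finite. Hence $\operatorname{gr}U$ is finite-dimensional. ∎

### 5.3. Exponential factors

Let $O$ be a discrete valuation ring of $K$ or $K_0$ with *coordinates* $y_1,\dots,y_n$. This means that $y_1$ is a uniformizer and that the dual derivations $\partial_i=\partial/\partial y_i$ preserve $O$. The completion of $O$ is then $k[[y_1]]$, where $k=\ker\partial_1$.

The $O$-combinations of $y_1\partial_1,\partial_2,\dots,\partial_n$ are called *logarithmic*. A finite-dimensional flat connection $U$ is *regular along $O$* if it has a lattice stable under logarithmic derivations. We recall the classical decomposition.

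**Lemma 5.4.** *Over a finite extension $k'((y_1^{1/q}))$, the connection $U$ is a direct sum of subconnections $U_\varphi$, indexed by polar parts $\varphi$, such that $\nabla-d\varphi$ is regular on $U_\varphi$. If $D$ is logarithmic and $\nabla_D$ preserves some lattice of $U$, then no $D\varphi$ has a pole. The connection is regular if and only if all $\varphi$ vanish.*

Here $d\varphi$ is the ordinary differential. The factors $\varphi$, counted with multiplicity and taken modulo series without pole, do not depend on the coordinates, and Galois conjugation permutes them.

*Proof.* Put $\vartheta=\nabla_{y_1\partial_1}$. By the Turrittin–Levelt theorem [17], after extension $U=\bigoplus k'((y_1^{1/q}))\otimes_{k'} W_\lambda$. Here $W_\lambda$ is the generalized kernel of $\vartheta-\lambda$, and $\lambda=y_1\partial_1\varphi+\alpha$ with $\alpha\in k'$.

For $j\ge2$, the commutator of $\nabla_{\partial_j}-\partial_j\varphi$ with $\vartheta-\lambda$ is the scalar $-\partial_j\alpha$, which commutes with $\vartheta-\lambda$. So $\nabla_{\partial_j}-\partial_j\varphi$ preserves $W_\lambda$, and the lattice generated by $W_\lambda$ proves the first assertion.

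If $D\varphi$ has a pole, the iterates of $\nabla_D$ have unbounded pole orders on $U_\varphi$, so no lattice is stable. Finally, a stable lattice over the extension intersects $U$ in a stable lattice. ∎

**Lemma 5.5.** *The space $U$ of Lemma 5.2, regarded as a connection over $K_0$, is regular along every prime element $\pi$ of $\mathbb C[[\xi]]$.*

*Proof.* Let $O$ be a valuation ring of $K$ above $\pi$. It is the localization of the completion of $\widetilde R$ at a prime of height one. Since we are in characteristic zero, it has coordinates, and $O\otimes\mathcal T=\bigoplus O\,\partial_i$. Moreover logarithmic derivations along $\pi$ extend to logarithmic derivations of $O$. It suffices to prove regularity along each such $O$, and then intersect the finitely many stable lattices.

The maximal ideal of $O$ contracts in $\widetilde R$ either to zero or to a prime of height one which generates it. As $\mu\le1$, in both cases
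$$y_1\partial_1\in O\otimes\mathcal G.\tag{5.6}$$

Suppose first that $Ly_1$ is a unit for some $L\in\underline{\mathcal L}$. Then $L$ cannot annihilate an element having a pole, so $K^+\subset O$. The basis of Lemma 5.1 generates a stable lattice. The same argument applies if $L\in\mathcal L$.

Otherwise all elements of $\mathcal L\cup\underline{\mathcal L}$ are logarithmic. Each of them kills one of the two bases of Lemma 5.1, and hence preserves a lattice. By Lemma 5.4, $L\varphi$ has no pole for these $L$. The logarithmic derivations with this property are closed under brackets and $O$-combinations. By (5.6) they include $y_1\partial_1$. Thus every $\varphi$ is zero. ∎

## §6. Passage from divisors to the origin

*Proof of Step 1.* Regard $U$ as a connection over $K_0$, and take the minimal monic equation of $\omega$ for $\nabla_{\mathsf E}$. We show that its coefficients have nonnegative order. For $n=1$ this is Lemma 5.5 and Fuchs' criterion.

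*Reduction to $n=2$.* Fix a basis of $U$. For each of the finitely many prime factors $\pi$ of the denominators of the connection, fix also a basis of a stable lattice along $\pi$. If $\Gamma$ is the connection form in that basis, then $\pi\Gamma$ and $d\pi\wedge\Gamma$ have denominators prime to $\pi$. Conversely, this property implies regularity.

After a linear change of variables, all the nonzero series involved are regular in $\xi_1$. Restrict to a plane $(\xi_1,c_2s,\dots,c_ns)$ with $c$ general. These series keep their orders, and the relevant resultants and discriminants remain nonzero. So coprime series remain coprime, and reduced ones remain reduced. The restricted connection is regular along every prime, and the restricted equation is still minimal. We may therefore assume $n=2$.

*The case $n=2$.* Blow up the origin of $\operatorname{Spec}\mathbb C[[\xi]]$, and then further points, until the exceptional curves and the transform of the polar locus have simple normal crossings. For each component $C$, let $\rho_C$ be the largest pole order of the exponential factors along $C$. Put $D=\sum\rho_CC$. By Lemma 5.5, $D$ is supported on exceptional curves. Choose a common ramification index $q$.

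We claim that $D\cdot C\ge0$ whenever $\rho_C>0$. The leading terms of the elementary symmetric functions of the $\varphi^q$ define rational sections $s_j$ of $\mathcal O(jqD)|_C$, not all zero. It suffices to show that they have no poles.

At a point of $C$, choose coordinates such that $C=\{y_1=0\}$ and all poles lie on $y_1y_2=0$. Let $\rho_1,\rho_2$ be the coefficients of $D$ along these two curves. Adjoin $z_i=y_i^{1/q}$ to the local ring, obtaining a ring $S$, and consider
$$\Xi=y_1^{\rho_1}y_2^{\rho_2}\,\nabla_{y_1\partial_1}.$$
By Lemma 5.4, the iterates of $\Xi$ on our fixed basis have bounded pole orders along $z_1=0$ and along $z_2=0$. They have no other poles. Hence they generate a finitely generated $S$-module $V$, stable under $\Xi$.

The operator $\Xi$ acts linearly on $V/z_1V$, so its eigenvalues at the generic point are integral over $S/z_1S$. Since $\rho_1>0$, these eigenvalues do not depend on the stable lattice along $z_1=0$. In the lattice of Lemma 5.4, they are
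$$-\rho_1\,\big(y_1^{\rho_1}y_2^{\rho_2}\varphi\big)\big|_{z_1=0}.$$
The symmetric functions of their $q$-th powers are, up to constants, the local expressions of the $s_j$. These are therefore regular, which proves the claim.

It follows that $D^2\ge0$. The intersection form on exceptional curves is negative definite, so $D=0$. In particular $U$ is regular along the first exceptional curve. Its valuation is $\operatorname{ord}$, and $\mathsf E$ is logarithmic along it. Fuchs' criterion gives (4.5). ∎

## §7. Fuchsian differentials on an arc

*Proof of Step 2.* We may assume $y(0)=0$. Put $y_i=(t\partial_t)^iy$. By Fuchs' criterion there is $s\ge0$ such that $dy_0,\dots,dy_{s-1}$ are independent and
$$dy_s=\sum_{i<s}a_i\,dy_i,\qquad a_i\in\mathbb C[[t]].\tag{7.1}$$
This equality follows from finitely many relations (3.7). They may involve auxiliary series, which we have to eliminate.

List all the series involved, minus their constant terms, in a vector $f=(y_0,\dots,y_s,\dots)$. Apply 3.3 with $\mathcal A=\mathbb C\{t,u\}$. The span of the gradients $G_u(f)$, $G\in I$, contains
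$$(-a_0,\dots,-a_{s-1},1,0,\dots,0).$$
It contains no nonzero vector supported in the first $s$ places. We can thus choose the splitting with $u_0,\dots,u_{s-1}$ among the $u'$, and then $u_s$ is among the $u''$.

Let $u'_j$ be any other coordinate of $u'$. The vector $V_j(f)$ of Lemma 3.4 is annihilated by all these gradients, so $(V_ju_s)(f)=0$. Hence $V_ju_s\in I$.

Let $\Theta$ be the convergent parametrization of Lemma 3.5, and put $l=2\nu$. Since $I$ vanishes on $\Theta$, we get
$$\partial\Theta_s/\partial\eta_j=t^l\,(\Delta^{-1}V_ju_s)(\Theta)=0.$$
So $\Theta_s$ depends only on $t,\eta_0,\dots,\eta_{s-1}$. If $s=0$, then $y=\Theta_0(t)$ converges.

Otherwise write $y=P_0+t^l\tilde y$ and $\theta=t\partial_t+l$. Then $y_i=P_i+t^l\theta^i\tilde y$, and
$$P_s+t^l\theta^s\tilde y-\Theta_s(t,\tilde y,\dots,\theta^{s-1}\tilde y)=0.\tag{7.2}$$
Apply $d$ to (7.2) and compare with (7.1). This shows that the linearization of (7.2) along $\tilde y$ is $t^l(\theta^s-\sum a_i\theta^i)$. Its leading coefficient divides the others, so $\tilde y$ converges by (M). ∎

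Proposition 4.2 is now completely proved.

## §8. From formal maps to holomorphic maps

*Proof of Theorem 2.3.* Let $\mathcal H\in R\{\sigma\}^{N'}$ vanish at $0$ and satisfy $\Psi(x,\mathcal H)=0$ for all $\Psi\in\mathfrak q$. We claim that $\mathcal H$ sends $X\times\mathbb C^p$ into $X'$.

Let $\rho'$ be a real-valued analytic function vanishing on $X'$. Since $\rho'(u,\bar h)\in I\subset\mathfrak Q$, Proposition 4.2 gives $\rho'(\mathcal H,\bar h)=0$. Conjugate this identity, writing $G^*(Z,\zeta,\sigma')=\bar G(\zeta,Z,\sigma')$. We get $\rho'(h,\mathcal H^*(x,\sigma'))=0$. Each coefficient in $\sigma'$ of $\rho'(u,\mathcal H^*(x,\sigma'))$ therefore belongs to $\mathfrak q$. Hence
$$\rho'\big(\mathcal H(x,\sigma),\mathcal H^*(x,\sigma')\big)=0,$$
and the claim follows on taking $\zeta=\bar Z$ and $\sigma'=\bar\sigma$.

Apply (P) to generators of $\mathfrak q$, with extra unknowns expressing membership in the ideal of $\mathcal X$. This gives such an $\mathcal H$ passing through $h$, and proves the first assertion.

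Now assume (S). Choose $n-N$ linear forms $\lambda$ such that $(Z,\lambda)$ is finite on $\mathcal X$. Then $R$ is a finite torsion-free module over $\mathbb C\{Z,\lambda\}$, so it embeds in a free module of finite rank. By flatness, the embedding persists after adjoining variables or completing.

A series $\Psi\in R\{u\}$ thus has components $\sum_\beta\lambda^\beta\Psi_{j\beta}(Z,u)$. It lies in $\mathfrak q$ exactly when all $\Psi_{j\beta}(Z,h(Z))$ vanish. Apply (P) to generators of the ideal of all convergent relations between $Z$ and $h(Z)$. The resulting $\mathcal H(Z,\sigma)$ annihilates the $\Psi_{j\beta}$, hence $\mathfrak q$, and the claim applies. ∎

*Proof of Corollary 2.4.* It suffices to show that $h|_{\mathcal X}$ converges. Indeed $Z\circ\gamma$ has generic rank $N$, so (G) then applies.

In case (1), the holomorphic maps $\sigma\mapsto\mathcal H(x,\sigma)$ are constant for $x\in X$ near $0$. Hence $h|_{\mathcal X}=\mathcal H(x,0)$.

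In case (2), the series $\rho'(h,\bar h)$ generate the formal ideal of $\mathcal X$. Their $Z$-gradients are $\rho'_u(h,\bar h)\,h_Z$, and $h_Z$ is invertible and killed by $\underline{\mathcal L}$. By holomorphic nondegeneracy, the iterated $\underline{\mathcal L}$-derivatives of the $\rho'_u(h,\bar h)$ span $K^N$. Using fields that preserve $R$, these derivatives are gradients of elements of $I$. So $r=N$ and $\mathfrak Q=(u-h)$. Proposition 4.2 then gives $\mathcal H=h$ on $\mathcal X$. ∎

*Proof of Corollary 2.5.* Replace $\hat\sigma(Z)$ by a Taylor polynomial of high degree. This gives the required holomorphic map $H$. If $h$ is a formal equivalence, then $H$ is biholomorphic, and the complexification of $X'$ is irreducible of dimension $n$. It contains the complexification of $H(X)$, so the two coincide. Thus $H(X)=X'$. ∎

## §9. Order of nonminimality at complex tangents

*Proof of Corollary 2.6.* Complexify a parametrization $\varphi$, and first regard $(\varphi,\bar\varphi)$ as an arbitrary pair $(\varphi,\psi)$ of holomorphic germs on $\mathbb C^n$. For each set $J$ of $N+1$ coordinates, the Jacobian derivation
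$$L_Jf=\det\frac{\partial(f,\varphi)}{\partial x_J}$$
annihilates $\varphi$. There are similar derivations for $\psi$.

Some $n\times n$ determinant of these fields and their brackets is a nonzero polynomial in the derivatives of $(\varphi,\psi)$. Indeed the manifold $\operatorname{Im}w_j=|z_1|^{2j}$, $1\le j\le2N-n$, is of finite type. Let $P$ be the squarefree part of this polynomial.

The ideal of maximal minors of $\mathcal G$ is stable under $\mathcal G$. So if $\mu>0$, either it is zero, or it vanishes on a hypersurface to which all $L_J$ are tangent. In both cases the jet of $(\varphi,\psi)$ lies, along a hypersurface through $0$, in the algebraic set
$$\Sigma=\{P=0,\ L_JP=0\text{ for all }J\}.$$

This set has codimension at least two. To see this, let $P_0$ be an irreducible factor of $P$. The maximal minors of an $N\times n$ matrix have no common factor, so some $L_J$ is nonzero modulo $P_0$. The coefficients of the highest derivatives in $L_JP_0$ are those of the product of the symbols of $L_J$ and $P_0$. This product is nonzero modulo $P_0$. Hence $P_0$ does not divide $L_JP$.

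We now use an argument of Tougeron [25]. Let $\Sigma$ be any algebraic set of $k$-jets of codimension at least $d$. Fix a $d$-plane through $0$, and let $\mathfrak a$ be the pull-back of the ideal of $\Sigma$ to that plane. The $(k+l)$-jets for which
$$\dim\mathcal O/(\mathfrak a+\mathfrak m^{l+1})>l$$
form an algebraic set $B_l$. Outside $B_l$ one has $\mathfrak m^l\subset\mathfrak a$, so these sets decrease with $l$.

If their codimensions were bounded, some jet would have all its extensions in all the $B_l$. But polynomials vanishing to a given order at $0$, of sufficiently large bounded degree, realize every $k$-jet at every other point. By a dimension count, adding a general such polynomial makes the preimage of $\Sigma$ in the plane finite. Hence $\operatorname{codim}B_l\to\infty$.

Apply this to the set $\Sigma$ above with $d=2$, and to $\{\varphi=0\}$ with $d=N$. We obtain $\mu=0$ and (S) outside algebraic sets of arbitrarily large codimension. The jets $(\varphi,\bar\varphi)$ form a real form of the jet space, so restriction to them does not decrease codimension.

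For the last assertion, take the codimension greater than $n$. Thom's transversality theorem in finitely many charts, the density of real-analytic maps, and Corollary 2.5 give the result. ∎

Next let $M$ be given by $w=F(z,\bar z)$, with a nondegenerate complex tangent and $m\ge3$. Use $(z,\zeta)\in\mathbb C^{2m}$ as coordinates on its complexification. Put $F^*(z,\zeta)=\bar F(\zeta,z)$, $\alpha=F^*_z$ and $\beta=F_\zeta$. By nondegeneracy, $(\alpha,\beta)$ is also a coordinate system.

Where $\alpha\ne0$ and $\beta\ne0$, the fields of $\mathcal L$ span $\ker\alpha$ in the $z$-directions, and those of $\underline{\mathcal L}$ span $\ker\beta$ in the $\zeta$-directions. Evaluating $\beta\,d\zeta$ and $\alpha\,dz$ on their brackets gives, up to sign, the bilinear forms $F_{z\zeta}$ and $F^*_{z\zeta}$ on $\ker\alpha\times\ker\beta$.

**Lemma 9.1.** *Let $B_1,B_2$ be holomorphic $m\times m$ matrices whose values at $0$ span a plane stable under conjugate transposition. Outside an analytic set of codimension at least two, $\alpha$ and $\beta$ are nonzero, and $B_1,B_2$ are independent on $\ker\alpha\times\ker\beta$.*

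*Proof.* The tangent cone of the exceptional set lies in the corresponding set for $B_1(0),B_2(0)$. We may therefore assume the matrices constant.

A form vanishes on $\ker\alpha\times\ker\beta$ exactly when it equals $\alpha\otimes a+b\otimes\beta$. For a given form of rank one, the possible pairs $([\alpha],[\beta])$ make up a set of dimension $m-1$. For rank two they make up a curve, and for higher rank there are none.

Only finitely many members of the pencil have rank one. Otherwise all members would share a left factor or a right factor, hence both by conjugation, which is impossible in a plane. The exceptional pairs thus have dimension at most $\max(2,m-1)\le2m-4$ in $\mathbb P^{m-1}\times\mathbb P^{m-1}$. ∎

*Proof of Corollary 2.7.* Nonflatness means that $F_{z\zeta}(0)$ and $F^*_{z\zeta}(0)$ are independent. Lemma 9.1 gives $\mu=0$. If $F(0,\zeta)\not\equiv0$, then (S) holds and Corollary 2.5 applies.

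Otherwise nondegeneracy forces $F_{z\zeta}(0)$ to be invertible. At a general point, the vectors $(-F_z,1)$, $(\alpha,0)$ and $(F_{z\zeta}v,0)$, $v\in\ker\beta$, then span $\mathbb C^{m+1}$. So $M$ is holomorphically nondegenerate, and Corollary 2.4 applies. ∎

## §10. Necessity of the hypotheses

*Proof of Theorem 2.8(a).* Put
$$A_0=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad A_1(w)=A_0+wJ,\qquad w_r=\frac{w}{1+2irw}.$$
For $j=0,1$, define $T_j(w,r)$, holomorphic near $0$, by
$$\partial_rT_j=-2A_j(w_r)T_j,\qquad T_j(w,0)=\mathrm{Id}.$$
Writing $\dagger$ for conjugate transposition, let $M_j$ be given by
$$\operatorname{Im}w=|w|^2|y|^2,\qquad\operatorname{Re}w=z^\dagger T_j(w,|y|^2)z+|y|^2+\tfrac12\operatorname{Re}(y\cdot y).\tag{10.1}$$

Let $\Phi_j$ solve $w^2\Phi_j'=i\Phi_jA_j$ on $\operatorname{Re}w>0$ and be unitary for real $w$. We take $\Phi_0=\exp(-iA_0/w)$. Then $T_j=\Phi_j(w_r)^{-1}\Phi_j(w)$. The first equation of (10.1) says that $w_r=\bar w$ for $r=|y|^2$. On that hypersurface, therefore, $T_j=\Phi_j^\dagger\Phi_j$ where $\operatorname{Re}w>0$, and $T_j$ is Hermitian everywhere by analyticity.

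Thus $M_j$ is a graph $w=F$ of the announced form. It satisfies (S) and lies in the strictly pseudoconvex hypersurface $\operatorname{Re}w=\operatorname{Re}F$.

*Minimality.* After complexification, $1/F^*-1/F=2i\,y\cdot\bar y$. Let $B$ and $B^*$ be the mixed Hessians of $F$ and $F^*$. On $\ker\alpha\times\ker\beta$ we obtain
$$(F/F^*)^2B^*=B-2iF^2|dy|^2.$$
Here $F/F^*$ is a unit, and $F$ is irreducible because its quadratic part is nondegenerate. Lemma 9.1, applied to $B$ and $|dy|^2$, gives $\mu\le2$.

At a real point other than $0$, we have $F\ne0$ and $\alpha\ne0$. The form $B$ is close to the identity, while $|dy|^2$ is nonzero and degenerate on every hyperplane. The two Levi forms are thus independent, and the point is CR and minimal.

*Formal equivalence.* The equation $w^2G'=i(GA_1-A_0G)$ has a unique formal solution $G=\sum G_kw^k$ with $G_0=\mathrm{Id}$. Indeed it reads
$$(k-1)G_{k-1}=i\big([G_k,A_0]+G_{k-1}J\big).$$
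This determines the off-diagonal part of $G_k$, and the next equation determines its diagonal part.

The inverse of $\sum G_k^\dagger w^k$ solves the same equation, so it equals $G$. Moreover $T_1=G(w_r)^{-1}T_0\,G(w)$, since both sides solve the same initial value problem in $r$. Hence $(G(w)z,y,w)$ is a formal equivalence $M_1\to M_0$.

*Absence of a biholomorphism.* The set $M_j\setminus\{0\}$ lies in $\operatorname{Re}w>0$. There the functions $z^\flat=\Phi_j(w)z$ and $v=w-i/w-\frac12y\cdot y$ transform both systems (10.1) into
$$\operatorname{Im}(-1/w)=|y|^2,\qquad\operatorname{Re}v=|z^\flat|^2.$$
The Levi pencil is spanned by $|dz^\flat|^2$ and $|dy|^2$ on a hyperplane of $\mathbb C^5$. Where $z\ne0$, the form $|dz^\flat|^2$ is, up to a factor, its only nonzero member of rank at most two. Its kernel is therefore invariant under CR equivalences.

Where also $y\ne0$, the map $(z^\flat,v)$ is a submersion to the Heisenberg sphere. Its fibres are strictly pseudoconvex hypersurfaces in the ambient fibres, and their complex tangent spaces are this kernel. A holomorphic function annihilated by the kernel is thus constant on the ambient fibres.

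Suppose that $\Psi:(z,y,w)\mapsto(z',y',w')$ is a biholomorphism $(M_1,0)\to(M_0,0)$. Near a general point it induces a local automorphism of the Heisenberg sphere. By the Poincaré–Alexander theorem, this is a projective map $\Pi$. Consequently
$$\big(\Phi_1(w)z,\,v(y,w)\big)=\Pi^{-1}\big(\Phi_0(w')z',\,v(y',w')\big).$$
The right side is single-valued and meromorphic on a ball about $0$ with $\{ww'=0\}$ removed. So $\Phi_1$ has trivial monodromy around $w=0$.

But in the variable $\kappa=1/w$, its equation is $d\Phi_1/d\kappa=-i\Phi_1(A_0+J/\kappa)$. The monodromy therefore has eigenvalues $e^{\pm2\pi}$, a contradiction. Finally, Corollary 2.5 excludes $\mu\le1$, so $\mu=2$. ∎

*Proof of Theorem 2.8(b).* Let $s=\bar z_1+|z_2|^2+i|z_2|^4$, and let $M$ be given by $w=z_1s$. It has the same CR vector fields as the graph of $s$, which is generic and of finite type at $0$. Hence $\mu(M)=0$.

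Choose polynomials $P_k\ne0$ and $Q_k$ of degree at most $k$ with $P_ke^s-Q_k=O(s^{2k+1})$. Normalize them so that the largest coefficient of $P_k$ has modulus $1$. Then $|P_ke^s-Q_k|\le2/k!$ for $|s|\le1$. Put
$$f=\sum_{k\ge1}k!\,z_1^kP_k(w/z_1),\qquad g=\sum_{k\ge1}k!\,z_1^kQ_k(w/z_1).$$
The series $f$ diverges, but on $M$ the series $\phi=fe^s-g$ converges. So $(Z,f,g)$ is a formal map from $M$ to
$$M'=\{(Z,a,b)\in M\times\mathbb C^2:\ b=ae^s-\phi\}.$$

Suppose that a holomorphic map $M\to M'$ has the same $1$-jet. Its first three components form an automorphism of $M$. After composition with the inverse, the map becomes $(Z,\tilde f,\tilde g)$. Then $(f-\tilde f)e^s=g-\tilde g$ in $\mathbb C[[z_1,z_2,s]]$.

In both differences, the coefficient of each monomial in $z_1,z_2$ is a polynomial in $s$. Since $e^s$ is not rational, $f=\tilde f$. This contradicts the divergence of $f$. ∎
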